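# A sextic lower bound for the Hilbert number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd $m\ge3$ we construct a real planar polynomial vector field of degree at most $54m$ with at least $m^6$ hyperbolic limit cycles. Hence the Hilbert number $H(n)$ grows at least like $n^6$. The best previous lower bound had order $n^4$. The cycles are first built in a piecewise smooth system and then transferred to a polynomial system by regularization and two successive blowups.

## 1. Introduction

Let $H(n)\in\mathbb N\cup\{\infty\}$ be the supremum of the number of limit cycles of real planar polynomial vector fields of degree at most $n$. The second part of Hilbert's sixteenth problem concerns this number. Smale's thirteenth problem [11] asks whether $H(n)\le n^q$ for a universal constant $q$.

### Previous results

The known asymptotic lower bounds have the following orders.

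| Order | Source |
|---|---|
| $n^2$ | Otrokov [8], 1954 |
| $n^2\log n$ | Christopher and Lloyd [1], 1995; refined in [3, 4] |
| $n^2(\log n)^2$ | Qin and Sun [9], October 2026 |
| $n^{2.221004}$ | Liu, Qin and Sun [6], November 2026 |
| $n^4$ | the preprint [10], December 2026 |

The last result is the best I know of. It gives, for each $m\ge2$, a field of degree at most $12m$ with $m^4$ nested hyperbolic limit cycles around its only equilibrium. A proof that $H(n)<\infty$ has been announced (see the introduction of [6]); it is not used here.

### New results

**Theorem 1.** *For every odd $m\ge3$ there is a real planar polynomial vector field of degree at most $54m$ with at least $m^6$ hyperbolic limit cycles. Consequently*
$$H(n)\ge\Big(\frac n{54}-2\Big)^6\qquad(n\ge162).$$

Thus the order $n^4$ is not optimal, and Smale's inequality fails for every $q<6$. The new bound exceeds $(n/12)^4$ for all $n\ge1500$. The theorem does not decide whether Smale's inequality holds for some larger exponent.

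Theorem 1 comes from a construction with bounded degree in one variable.

**Theorem 2.** *For every odd $N\ge3$ there is a polynomial vector field in the $(x,u)$-plane, of degree at most $28N$ in $x$ and at most $24$ in $u$, with at least $N^3$ hyperbolic limit cycles.*

### Method and credit

Kristiansen and Hogan [5] treat a piecewise smooth system as the singular limit of a smooth one. They use an analytic transition function with algebraic tails, outside the class of Sotomayor and Teixeira [12], and resolve the limit by two successive blowups.

We use this idea as a construction. We choose the transition functions and a coordinate $u$ so that the regularized system is *polynomial*. Its scaling charts $u=\delta^{-i}\hat u$ show, alternately, the smooth pieces and the blown-up switching lines. This use of separated scales is also close to patchworking [4]. A second blowup, along a curve $z=x^r$, converts degree $O(N)$ in one variable into total degree $O(\sqrt N)$.

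The count $N^3$ has an algebraic source. We construct a rational function $F$ of degree $2N+1$ such that, for $h$ in $N$ disjoint intervals, the equation $F=h$ has only one pair of nonreal roots $p,\bar p$. For a real rational function $G$,
$$\sum_{\text{real roots}}G(t)-\sum_{\text{all roots}}G(t)=-2\operatorname{Re}G(p).$$
Our $G$ contains a factor $t^K$ with $K$ of order $N^2$, so the right side changes sign $N^2$ times on each interval. Nevertheless, both sums on the left can be realized in degree $O(N)$. In the first, $K$ enters only as a coefficient of a differential equation. The second is a rational function of $h$ of degree $O(N)$, because $F$ has a pole of order $N+1$ at infinity.

The fact that large exponents cost no degree is exploited in [6], where order $n^2$ transition maps are fitted into degree $n$ by a different construction. The degree reduction in the second sum is a relative of the roots-of-unity argument in Waring's problem for polynomials (see [7]). I know [10] only through its statement, so I make no claim about overlap with its methods. The proofs below use none of the earlier lower bounds.

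## 2. From piecewise polynomial to polynomial fields

A real function *has $W$ sign changes* on an interval if it takes nonzero values of alternating signs at $W+1$ successive points.

A *strip system* consists of five polynomial vector fields $X_0,\dots,X_4$ in the $(x,y)$-plane, where $X_j$ governs the strip $j-1<y<j$. We use only its *crossing orbits*. These are concatenations of orbit segments that stay in $-1<y<4$ and meet the lines $y=0,1,2,3$ only at points where the $y$-components of the two adjacent fields are nonzero and have the same sign.

**Definition.** A smooth vector field or a strip system has *property $\mathcal R(W)$* if there are a compact vertical segment $\Sigma$ transverse to the field, and finitely many disjoint compact intervals $\Sigma_k$ in the interior of $\Sigma$, such that:

1. The orbit of every point of each $\Sigma_k$ returns to $\Sigma$, and its first return is in the interior of $\Sigma$.
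2. If $\Pi$ is the first return map, then $\Pi-\mathrm{id}$ has at least $W$ sign changes in total on the intervals $\Sigma_k$.

For a strip system, $\Sigma$ must lie in one open strip and the orbits must be crossing orbits.

The definition does not depend on the coordinate on $\Sigma$. It is unaffected by multiplying a field by a function that is positive along $\Sigma$ and the relevant orbit segments. For smooth fields, Gronwall's inequality and transversality show that it persists under perturbations that are uniformly small on a sufficiently large compact set.

**Lemma 3 (polynomial regularization).** *Suppose a strip system has property $\mathcal R(W)$, and its five fields have degree at most $D$ in $x$ and at most $2$ in $y$. Then some polynomial field of degree at most $D$ in $x$ and at most $24$ in $u$ has property $\mathcal R(W)$.*

*Proof.* For $0<\delta<1$ and $u>0$ put
$$\omega_i(u)=\frac{\delta^iu}{1+\delta^iu}\quad(0\le i\le8),\qquad Y=-1+\omega_0+\omega_2+\omega_4+\omega_6+\omega_8 .$$
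Then $Y$ is an increasing diffeomorphism from $(0,\infty)$ onto $(-1,4)$. Define increasing transition functions $\theta_j=\omega_{2j-1}\circ Y^{-1}$ and the regularized field
$$X^\delta=X_0+\sum_{j=1}^4\theta_j(y)\,(X_j-X_{j-1}).$$

Consider the two points $u=\delta^{-(2j-1)\pm1/2}$. As $\delta\to0$, we have $Y(u)\to j-1$ at both, while $\omega_{2j-1}(u)$ tends to $0$ at the smaller point and to $1$ at the larger. By monotonicity, $\theta_j$ tends to the indicator function of $\{y>j-1\}$, uniformly outside any neighbourhood of $j-1$. Hence $X^\delta\to X_j$ uniformly on compact subsets of the $j$-th open strip. Gronwall's inequality gives convergence of orbit segments there.

In a small fixed neighbourhood of a crossing point on $y=j-1$,
$$X^\delta=(1-\theta_j)X_{j-1}+\theta_jX_j+o(1).$$
This field is bounded, and its $y$-component has a fixed sign and is bounded away from zero, uniformly for small $\delta$. An orbit therefore crosses the layer $|y-(j-1)|\le\gamma$ in time $O(\gamma)$ and with displacement $O(\gamma)$. The constants are independent of $\delta$ and $\gamma$.

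Each return involves finitely many crossings. Letting first $\delta\to0$ and then $\gamma\to0$ gives the following: if $\delta_n\to0$ and $q_n\to q$ in $\Sigma_k$, then the $X^{\delta_n}$-orbit of $q_n$ converges uniformly to the crossing orbit of $q$, up to a time slightly beyond its first return. By compactness and transversality, the first return map of $X^\delta$ is defined on every $\Sigma_k$ for small $\delta$ and converges to $\Pi$. So $X^\delta$ has property $\mathcal R(W)$ for some $\delta>0$.

Write $X^\delta=(P,Q)$. In the coordinates $(x,u)$, after multiplication by $Y'(u)>0$, this field becomes $(Y'P,Q)$. Both components are polynomials in $x$ of degree at most $D$. Their coefficients are rational functions of $u$, bounded at infinity, with denominators dividing
$$\prod_{j=0}^4(1+\delta^{2j}u)^4\;\prod_{j=1}^4(1+\delta^{2j-1}u).$$
This polynomial has degree $24$ and is positive for $u>0$. Multiplying by it gives the required field. ∎

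**Lemma 4 (blowup along a curve).** *Suppose a polynomial field $(P,Q)$, of degree at most $D$ in $x$ and at most $b$ in $u$, has property $\mathcal R(W)$. Then for every integer $r\ge1$ some polynomial field of total degree at most $(b+2)r+D/r$ has property $\mathcal R(W)$.*

*Proof.* In $P$ and $Q$ replace every power $x^{qr+s}$, where $0\le s<r$, by $x^sz^q$. Call the resulting polynomials $\tilde P(x,z,u)$ and $\tilde Q(x,z,u)$. For $\nu>0$ consider the polynomial field in the $(x,z)$-plane given by
$$\dot x=\tilde P,\qquad \dot z=rx^{r-1}\tilde P+\nu\tilde Q,\qquad\text{with }u=\frac{z-x^r}{\nu}.$$
Its degree is at most $2(r-1)+D/r+br$. In the global coordinates $(x,u)$ it reads
$$\dot x=\tilde P(x,x^r+\nu u,u),\qquad \dot u=\tilde Q(x,x^r+\nu u,u).$$
As $\nu\to0$ this converges to $(P,Q)$ uniformly on compact sets, so it has property $\mathcal R(W)$ for small $\nu$. The change of coordinates preserves vertical segments. ∎

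The next lemma is the standard argument with rotated vector fields [2].

**Lemma 5.** *If a polynomial field $X=(P,Q)$ has property $\mathcal R(W)$, then for some real $\alpha$ the field $X_\alpha=(P-\alpha Q,\,Q+\alpha P)$ has at least $W$ hyperbolic limit cycles.*

*Proof.* The displacement $d(s,\alpha)=\Pi_\alpha(s)-s$ is analytic near each $\Sigma_k\times\{0\}$. Let $\xi(t)$ be the derivative with respect to $\alpha$, at $\alpha=0$, of a solution with fixed initial point. Then $\zeta=\det(X,\xi)$ satisfies
$$\dot\zeta=(\operatorname{div}X)\zeta+|X|^2,\qquad \zeta(0)=0.$$
So $\zeta>0$ at the return time, and hence $\partial_\alpha d\ne0$.

Near $\bigcup_k\Sigma_k\times\{0\}$ the set $\{d=0\}$ is therefore a smooth curve. By Sard's theorem, its projection to the $\alpha$-axis has arbitrarily small regular values. For such a value, every zero of $d(\cdot,\alpha)$ in $\bigcup_k\Sigma_k$ is simple. The sign changes persist, so there are at least $W$ zeros. Each gives a hyperbolic periodic orbit meeting $\Sigma$ in exactly one point, so these orbits are distinct. ∎

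## 3. A short sum with $N^3$ sign changes

Fix an odd integer $N\ge3$ and put $K=7N(N+1)$. For a large parameter $\lambda$ let
$$a_i=\lambda^i\quad(1\le i\le N),\qquad z_j=\tfrac12\lambda^j\quad(1\le j\le2N).$$
Thus $0<z_1<a_1<z_2<\dots<a_N<z_{N+1}<\dots<z_{2N}$. Define
$$F(x)=x\,\frac{\prod_{j=1}^{2N}(1-x/z_j)}{\prod_{i=1}^N(1-x/a_i)},\qquad \Phi(x)=x^{-K}F(x),$$
and
$$L=\frac{xF'}{F}=1+\sum_{j=1}^{2N}\frac{x}{x-z_j}-\sum_{i=1}^N\frac{x}{x-a_i},\qquad G=\frac{F'}{\Phi'}=x^K\frac{L}{L-K}.\tag{1}$$

The function $F$ is positive on each interval $(a_i,z_{i+1})$, so its residue $\rho_i$ at $a_i$ is positive. It has a pole of order $N+1$ at infinity. Since $N$ is odd, $F(x)\to-\infty$ as $x\to\pm\infty$.

Finally, put
$$J_k=(2\lambda)^k\big[\tfrac12,\tfrac52\big]\quad(1\le k\le N),\qquad J=\bigcup_{k=1}^NJ_k .$$

**Proposition 6.** *For all sufficiently large $\lambda$ the intervals $J_k$ are disjoint and the following statements hold.*

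**(a)** *For $h\in J$, the equation $F=h$ has exactly $2N-1$ real roots $t_2(h),\dots,t_{2N}(h)$. They are simple and depend analytically on $h$.*

**(b)** *There are pairwise disjoint compact intervals $I_2,\dots,I_{2N}\subset(0,\infty)$, containing no $a_i$, such that $I_j$ contains $z_j$ and $t_j(J)$. The derivative $\Phi'$ does not vanish on $I_j$, and $F'(t_j(h))$ has the sign of $\Phi'(z_j)$.*

**(c)** *There is a real rational function $\Theta$ with no pole on $J$, with denominator of degree at most $3N$, and with $\Theta(h)=O(|h|^{7N})$ at infinity, such that*
$$S(h)=\sum_{j=2}^{2N}G(t_j(h))-\Theta(h)$$
*has $N^2$ sign changes on each $J_k$.*

*Proof.* All limits in $\lambda$ are taken with $N$ fixed.

**Step 1: two nonreal roots.** For $1\le k\le N$, the product formula for $F$ gives
$$(2\lambda)^{-k}F(\lambda^k\tau)\longrightarrow g(\tau)=\frac{\tau(\tau-\frac12)}{\tau-1}=\frac32+(\tau-1)+\frac1{2(\tau-1)}\tag{2}$$
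as $\lambda\to\infty$, locally uniformly on $\mathbb C\setminus\{0,1\}$.

Write $s\in[\frac12,\frac52]$ as $s=\frac32+\sqrt2\cos\beta$ with $\beta\in[\frac\pi4,\frac{3\pi}4]$. The equation $g=s$ has the nonreal root
$$\tau(s)=1+\frac{e^{i\beta}}{\sqrt2},\qquad\text{with}\quad |\tau(s)|^2=s,\quad g'(\tau(s))=2\sin\beta\;e^{i(\pi/2-\beta)}\neq0.\tag{3}$$
By Rouché's theorem, for large $\lambda$ and $h=(2\lambda)^ks\in J_k$, the equation $F=h$ has nonreal roots $p(h)$ and $\overline{p(h)}$ with $\lambda^{-k}p(h)\to\tau(s)$, uniformly in $s$. Moreover,
$$L(p(h))\longrightarrow\ell(s):=\frac{\tau(s)\,g'(\tau(s))}{s},\qquad |\ell(s)|\le\frac2{\sqrt s}<3<K.\tag{4}$$
In particular, $p(h)$ is not a pole of $G$.

**Step 2: the real roots.** Let $2\le j\le N+1$. On $(a_{j-1},z_j)$ the function $F$ runs from $+\infty$ to $0$, so $F=h$ has a root $t_j(h)$ there.

Now let $N+2\le j\le2N$, and put $C_j=2^Nz_j\prod_{i=N+1}^{j-1}(-z_j/z_i)$. Locally uniformly on $\mathbb C\setminus\{0\}$,
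$$\frac{F(z_j\xi)}{C_j}\to\xi^{j-N}(1-\xi),\qquad \frac{z_j^K\,\Phi(z_j\xi)}{C_j}\to\xi^{j-N-K}(1-\xi).$$
Both limits vanish at $\xi=1$ with derivative $-1$. Choose $\vartheta\in(0,\frac12)$, independent of $\lambda$, such that both derivatives are negative on $[1-\vartheta,1+\vartheta]$ for all these $j$. Put $I_j=z_j[1-\vartheta,1+\vartheta]$.

For large $\lambda$, these intervals are disjoint and lie to the right of $z_{N+1}$. On each of them $F'$ and $\Phi'$ are nonzero and have the same sign. Since $|C_j|\ge\lambda^{N+2}/2$ and $\max J=O(\lambda^N)$, we also have $F(I_j)\supset J$. This gives a root $t_j(h)\in I_j$.

We have found $2+N+(N-1)=2N+1$ distinct roots, and $F$ has degree $2N+1$. So there are no other roots, and all are simple. This proves (a).

It remains to prove (b) for $2\le j\le N+1$. Put $I_j=[\min_Jt_j,\;z_j]\subset(a_{j-1},z_j]$. The function $F-h$ passes from positive to negative at its only zero in $(a_{j-1},z_j)$, so $F'(t_j(h))<0$.

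For $x\in(a_{j-1},z_j)$ we have
$$\frac{x}{x-z_i}-\frac{x}{x-a_i}<0\quad(i\le N),\qquad \frac{x}{x-z_i}<0\quad(i>N).$$
Hence $L(x)<1$ by (1), and $\Phi'=\Phi\,(L-K)/x<0$ on this interval. Also $\Phi'(z_j)<0$, because $z_j$ is a simple zero and $\Phi$ is positive to its left. This proves (b).

**Step 3: the sum over all roots.** Define
$$\Theta(h)=\sum_{F(t)=h}G(t),$$
summing over all $2N+1$ complex roots with multiplicity. As a symmetric function of the roots, $\Theta$ is a real rational function of $h$.

The function $L$ has degree $3N$. It satisfies $L(0)=1$ and $L(\infty)=N+1\ne K$, and its poles are the $z_j$ and $a_i$. By (1), the finite poles of $G$ are the solutions of $L=K$. There are at most $3N$ of them, counted with multiplicity.

At such a pole $t_*$, the value $F(t_*)$ is finite and nonzero, and $F'(t_*)=KF(t_*)/t_*\neq0$. So $t_*$ contributes to $\Theta$ a pole of at most the same order at $h=F(t_*)$. The roots of $F=h$ stay bounded when $h$ is bounded, so $\Theta$ has no other finite poles. Its denominator therefore has degree at most $3N$. By (b) and (4), it has no pole on $J$.

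As $h\to\infty$, exactly $N$ roots tend to the points $a_i$, where $G$ is finite. The other $N+1$ roots tend to infinity and are $O(|h|^{1/(N+1)})$. Since $G(t)=O(|t|^K)$ at infinity,
$$\Theta(h)=O\big(|h|^{K/(N+1)}\big)=O(|h|^{7N}).$$

**Step 4: oscillation.** By the definition of $\Theta$,
$$S(h)=-2\operatorname{Re}G(p(h))\qquad(h\in J).$$
Thus (1) and (4) give
$$\lambda^{-kK}S\big((2\lambda)^ks\big)\longrightarrow2\operatorname{Re}\Gamma(s),\qquad \Gamma(s)=\frac{\tau(s)^{K+1}\,g'(\tau(s))}{s\,(K-\ell(s))}\ne0.\tag{5}$$

As $s$ goes from $\frac12$ to $\frac52$, the point $\tau(s)$ moves in the upper half-plane from $\frac{1+i}2$ to $\frac{3+i}2$. The net decrease of its argument is
$$\frac\pi4-\arctan\frac13=\arctan\frac12>\frac{11}{24}>\frac\pi7 .$$
By (3), the argument of $g'(\tau(s))$ changes by $\pi/2$. By (4), $K-\ell(s)$ stays in the right half-plane, so its argument changes by less than $\pi$. A continuous argument of $\Gamma$ therefore has a net decrease greater than
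$$\frac{K\pi}7-\frac{3\pi}2=\Big(N^2+N-\frac32\Big)\pi>(N^2+1)\pi .$$
It passes successively through $N^2+1$ consecutive multiples of $\pi$. At the corresponding points $\operatorname{Re}\Gamma$ is nonzero and alternates in sign. These finitely many points do not depend on $\lambda$, so (5) proves (c) for large $\lambda$. ∎

## 4. Realization by a strip system

**Proposition 7.** *For every odd $N\ge3$ there is a strip system with property $\mathcal R(N^3)$ whose fields have degree at most $28N$ in $x$ and at most $2$ in $y$.*

We will take a family of ovals that cross the $x$-axis at the roots $t_j(h)$ and at $N$ auxiliary points. We cut the plane along this axis and insert three strips. To first order, the passages at the $t_j(h)$ contribute approximately $\sum G(t_j(h))$ to the displacement, and one auxiliary passage contributes approximately $-\Theta(h)$.

*Proof.* Fix $\lambda$ as in Proposition 6. In each $J_k$ choose $N^2+1$ points at which $S$ alternates in sign. Let $\mu>0$ be the minimum of $|S|$ over all these points. The remaining parameters are chosen in the order $\eta,T,c,C,\varepsilon$. No degree bound depends on their values.

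**Step 1: the correction term.** Choose $\eta>0$ so small that
$$R(h)=\frac{\Theta(h)}{(1+\eta h)^{7N+1}}\qquad\text{satisfies}\qquad |R-\Theta|<\mu/3\ \text{ on }J.\tag{6}$$
The function $R$ is regular on $J$ and vanishes at infinity. Its denominator has degree at most $10N+1$.

**Step 2: a flow carrying the exponent $K$.** Put
$$v=-\frac{\Phi}{\Phi'}=\frac{x}{K-L}.$$
Its numerator has degree at most $3N+1$ and its denominator has degree at most $3N$. It is regular on every $I_j$. Since $\Phi$ has a simple pole at each $a_i$, the function $v$ is also regular there, with $v(a_i)=0$ and $v'(a_i)=1$.

Let $\varphi^t$ be the flow of $\dot x=v(x)$. The function $\Phi$ maps $I_j$ diffeomorphically onto an interval containing $0$, and $\Phi\circ\varphi^t=e^{-t}\Phi$. Hence $\varphi^t(I_j)\subset I_j$ for $t\ge0$, and $\varphi^t\to z_j$ uniformly on $I_j$ as $t\to\infty$. Moreover,
$$(\varphi^t)'(x)=e^{-t}\frac{\Phi'(x)}{\Phi'(\varphi^t(x))}\qquad(x\in I_j).\tag{7}$$

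By Hermite interpolation, choose a polynomial $w_0$ of degree at most $4N$ such that
$$w_0(z_j)=\frac1{|\Phi'(z_j)|}\quad(2\le j\le2N),\qquad w_0(a_i)=w_0'(a_i)=0\quad(1\le i\le N).$$
Writing $t_j=t_j(h)$, set
$$B_T(h)=\sum_{j=2}^{2N}\frac{|F'(t_j)|}{\Phi'(t_j)}\,(w_0\Phi')\big(\varphi^T(t_j)\big).$$
As $T\to\infty$, the last factor tends uniformly to $\operatorname{sgn}\Phi'(z_j)$. By Proposition 6(b), this equals $\operatorname{sgn}F'(t_j)$. So we can fix $T>0$ with
$$\Big|B_T-\sum_{j=2}^{2N}G(t_j)\Big|<\mu/3\quad\text{on }J.\tag{8}$$

**Step 3: auxiliary points.** Choose small closed intervals $A_i$ centred at the $a_i$, disjoint from each other and from the $I_j$. We require that $v$ be regular on $A_i$ and that $1/F$ map $A_i$ diffeomorphically onto a neighbourhood of $0$.

On the real line outside these intervals, $F$ is bounded above. So for large $c$ and all $h\in J$, the equation $F=c/h$ has exactly $N$ real roots $d_i(h)\in A_i$. Uniformly on $J$,
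$$d_i(h)=a_i+\frac{\rho_ih}{c}+O(c^{-2}),\qquad d_i'(h)=\frac{\rho_i}{c}+O(c^{-2}).\tag{9}$$
Since $T$ is fixed, for large $c$ the points $\varphi^t(d_i(h))$, $0\le t\le T$, stay in the interior of $A_i$. Also
$$\varphi^T(d_i(h))=a_i+\frac{e^T\rho_ih}{c}+O(c^{-2}),\qquad(\varphi^T)'(d_i(h))=e^T+O(c^{-1}).\tag{10}$$

Call the $3N-1$ functions $t_j(h)$ and $d_i(h)$ the *nodes*. Put
$$\kappa=\frac{e^T\rho_1}{c},\qquad w(x)=e^{-T}w_0(x)-\kappa\,R\Big(\frac{x-a_1}{\kappa}\Big),\qquad V=\frac{w\circ\varphi^T}{(\varphi^T)'},$$
and define
$$M(h)=\sum_{\text{nodes }x(h)}\frac{V(x(h))}{|x'(h)|}.\tag{11}$$

We compute the limit of $M$ as $c\to\infty$. All the following limits are uniform on $J$.

At the point $\varphi^T(d_1(h))$, the argument of $R$ in the definition of $w$ is $h+O(c^{-1})$. At the $\varphi^T$-image of every other node, this argument tends to $+\infty$. Thus $w$ is regular at all these points for large $c$.

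On each $I_j$ we have $e^Tw\to w_0$. By (7) and the identity $1/|t_j'|=|F'(t_j)|$, the total contribution of the nodes $t_j$ to (11) tends to $B_T$.

By (9) and (10), the contribution of $d_i$ is
$$\frac{\rho_1}{\rho_i}\,\frac{w(\varphi^T(d_i(h)))}{\kappa}\,\big(1+O(c^{-1})\big).$$
The part coming from $w_0$ is $O(c^{-1})$, because $w_0$ has a double zero at $a_i$. The part coming from $R$ tends to $-R(h)$ if $i=1$. It tends to $0$ if $i>1$, because $R(\infty)=0$.

Therefore $M\to B_T-R$. By (6) and (8), we can fix a large $c>(\max J)^2$ such that $|M-S|<\mu$ on $J$. Then
$$M\text{ has }N^2\text{ sign changes on each }J_k.\tag{12}$$

**Step 4: ovals through the nodes.** Put
$$f=\frac{F}{F^2+c},\qquad \mathcal E(h)=\frac{h}{h^2+c}.$$
The rational function $f$ has no real poles, vanishes at $0$ and at every $a_i$, and is $O(|x|^{-N-1})$ at infinity. Its denominator has degree $4N+2$. On $(0,\max J]$ both $\mathcal E$ and $\mathcal E'$ are positive. The identity
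$$f-\mathcal E(h)=\frac{(F-h)(c-hF)}{(F^2+c)(h^2+c)}$$
shows that, for $h\in J$, the real solutions of $f=\mathcal E(h)$ are exactly the nodes. At each node,
$$f'(x(h))\,x'(h)=\mathcal E'(h)>0.\tag{13}$$
So $f'(d_i(h))>0$, and $f'(t_j(h))$ has the sign of $\Phi'(z_j)$.

For $C>0$ consider the Hamiltonian and its vector field
$$E(x,y)=f(x)+C\,\frac{y-2y^2}{1+x^2},\qquad Z=(-E_y,\,E_x).$$
The level set $E=\mathcal E(h)$ has the equation
$$2\Big(y-\frac14\Big)^2=\frac18+\frac{q_h(x)}{C},\qquad q_h(x)=(1+x^2)\big(f(x)-\mathcal E(h)\big).\tag{14}$$
The function $(1+x^2)f$ has bounded derivative, and $\min_J\mathcal E>0$. Hence there is $x_0>0$ such that $xq_h'(x)<0$ for all $|x|\ge x_0$ and $h\in J$. Fix $C$ so large that $|q_h|<C/8$ on $[-x_0,x_0]$ for all $h\in J$.

The right side of (14) then lies in $(0,\frac14)$ on $[-x_0,x_0]$. Outside this interval it decreases to $-\infty$ as $|x|$ grows, with nonzero derivative. So the level set is a single regular oval, contained in $|y|<1$. It is a periodic orbit of $Z$. It meets $y=0$ exactly at the nodes, where the $y$-component of $Z$ is $f'(x)\ne0$.

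On $\frac14<y<\frac12$, the function $E(0,y)$ decreases from $C/8$ to $0$ with nonzero derivative. Also $0<\mathcal E(h)=|q_h(0)|<C/8$. Thus each oval meets the segment $\{0\}\times(\frac14,\frac12)$ exactly once, transversally.

**Step 5: inserting three strips.** Choose a polynomial $\sigma$ that is positive on every $A_i$ and has the sign of $\Phi'(z_j)$ on $I_j$. These are $3N-1$ disjoint compact intervals, so we can take $\deg\sigma\le3N$. Consider the following system.

| Strip | Vector field |
|---|---|
| $3<y<4$ | $Z(x,y-3)$ |
| $2<y<3$ | $\sigma(x)\,(-Tv(x),\,1)$ |
| $1<y<2$ | $\sigma(x)\,(\varepsilon w(x),\,1)$ |
| $0<y<1$ | $\sigma(x)\,(Tv(x),\,1)$ |
| $-1<y<0$ | $Z(x,y)$ |

At every node, $\sigma$ has the sign of $f'$. It keeps this sign along the trajectory $\varphi^t$, $0\le t\le T$, of that node. So for small $\varepsilon$, an orbit that reaches the band $0\le y\le3$ near a node passes through it as a crossing orbit and meets no pole of the fields.

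Let $\chi^t$ be the flow of $\dot x=w(x)$. An upward passage, which occurs where $f'>0$, acts on the $x$-coordinate by
$$\psi_\varepsilon=\varphi^{-T}\circ\chi^\varepsilon\circ\varphi^T,\qquad \psi_\varepsilon(x)=x+\varepsilon V(x)+O(\varepsilon^2).$$
A downward passage, which occurs where $f'<0$, acts by $\psi_\varepsilon^{-1}$.

Let $\Sigma$ be a compact subsegment of $\{0\}\times(3+\frac14,\,3+\frac12)$, with coordinate $E(0,y-3)$, whose interior contains the disjoint intervals $\Sigma_k=\mathcal E(J_k)$. For $\varepsilon=0$, every passage map is the identity. The orbit starting at $\mathcal E(h)$ then follows the oval (14), passes through the band once at each node, and first returns to $\Sigma$ at its starting point.

All crossings are transverse. Hence for small $\varepsilon$ the first return map $\Pi_\varepsilon$ is defined on each $\Sigma_k$ and is smooth in $\varepsilon$ and the initial point.

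The Hamiltonian is conserved in the two outer strips. A passage through the band at $x$ changes its value by
$$f\big(\psi_\varepsilon^{\pm1}(x)\big)-f(x)=\varepsilon\,|f'(x)|\,V(x)+O(\varepsilon^2),$$
where $\pm$ is the sign of $f'(x)$. The passage points are within $O(\varepsilon)$ of the nodes. Summing over them and using (11) and (13), we obtain
$$\Pi_\varepsilon(\mathcal E(h))-\mathcal E(h)=\varepsilon\,\mathcal E'(h)\,M(h)+O(\varepsilon^2)\qquad(h\in J).$$
By (12), for small $\varepsilon>0$ the displacement has $N^2$ sign changes on each of the $N$ intervals $\Sigma_k$.

**Step 6: degrees.** Write $\operatorname{den}$ for the denominator in lowest terms. We make each field polynomial by multiplying it by a polynomial in $x$ that is positive on the orbit segments used in its strip.

| Field | Multiplier | Resulting degree in $x$, at most |
|---|---|---|
| $Z(x,y)$ and $Z(x,y-3)$ | $(\operatorname{den}f)^2(1+x^2)^2$ | $8N+8$ |
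| $\sigma\,(\pm Tv,1)$ | $(\operatorname{den}v)^2$ | $3N+6N+1$ |
| $\sigma\,(\varepsilon w,1)$ | $(\operatorname{den}w)^2$ | $3N+2(10N+1)+4N$ |

For $N\ge3$, each bound is at most $28N$. All degrees in $y$ are at most $2$. The result is a strip system with property $\mathcal R(N^3)$. ∎

## 5. Proofs of the theorems

By Proposition 7 and Lemma 3, for every odd $N\ge3$ there is a polynomial field with property $\mathcal R(N^3)$, of degree at most $28N$ in $x$ and at most $24$ in $u$. The rotation in Lemma 5 preserves both degree bounds. This proves Theorem 2.

For Theorem 1, take $N=m^2$ and apply Lemma 4 to the field with property $\mathcal R(N^3)$, using $D=28m^2$, $b=24$ and $r=m$. We obtain a field with property $\mathcal R(m^6)$ and total degree at most
$$26m+28m=54m .$$
Lemma 5 gives $m^6$ hyperbolic limit cycles without increasing the degree.

Finally, for $n\ge162$ let $m$ be the largest odd integer with $m\le n/54$. Then $m\ge3$ and $m>n/54-2$, so $H(n)\ge(n/54-2)^6$. ∎
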